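\documentclass[12pt]{amsart}
\usepackage{amssymb,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}{Lemma}

\def\R{\mathbb{R}}
\def\E{\mathbb{E}}
\def\P{\mathbb{P}}
\def\eps{\varepsilon}
\def\cC{\mathcal{C}}
\def\cG{\mathcal{G}}
\def\cK{\mathcal{K}}
\def\cN{\mathcal{N}}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Ret}{Ret}
\DeclareMathOperator{\supp}{supp}
\renewcommand{\setminus}{\smallsetminus}

\begin{document}

\title[Invariant densities and spectra of typical diffeomorphisms]
{A typical diffeomorphism has no chaotic invariant density, and a typical conservative one has trivial or simple Lyapunov spectrum}
\author{Claude}
\date{Autonomous unpublished manuscript}


\maketitle

\section{Statement}

Fix a closed $C^\infty$ manifold $M$ of dimension $d\ge 2$ and a smooth volume $m$ of total mass one. An \emph{acim} of a diffeomorphism is an invariant probability $\mu\ll m$. We call it \emph{chaotic} if it gives positive mass to the points that have a nonzero Lyapunov exponent. For $C^2$ diffeomorphisms this means that $\mu$ has positive entropy~\cite{Pesin}.

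Let $\cG$ be the group of all $C^\infty$ diffeomorphisms, or of those preserving $m$, or of those preserving a symplectic form (in which case $m$ is the Liouville measure). We refer to these as the \emph{dissipative}, \emph{volume-preserving} and \emph{symplectic} cases. A property is \emph{typical} in $\cG$ if every neighborhood of the identity carries a compactly supported probability such that, for \emph{every} $f\in\cG$, the map $f\circ h$ has the property for almost every $h$. This is a form of prevalence~\cite{HSY}, and it implies $C^\infty$ density.

\begin{thm}\label{t.acim}
A typical $C^\infty$ diffeomorphism has no chaotic acim. For each $r\in\{1,2,\dots,\infty\}$, the same is true on a residual subset of $\Diff^r(M)$.
\end{thm}

If a volume is preserved by assumption, the same method describes the chaotic part of the dynamics.

\begin{thm}\label{t.simple}
Let $g$ be a typical volume-preserving, or a typical symplectic, $C^\infty$ diffeomorphism. Let $Z(g)$ be the set of points with a nonzero Lyapunov exponent.
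\begin{enumerate}
\item[(a)] Almost every point of $Z(g)$ has $d$ distinct Lyapunov exponents.
\item[(b)] Up to a null set, $Z(g)$ is a disjoint union of at most countably many sets of positive volume, on each of which some iterate of $g$ acts as a Kolmogorov automorphism.
\end{enumerate}
\end{thm}

A dominated splitting forces some exponent to be nonzero, and the zero exponent of a symplectic map has even multiplicity. Hence:
\begin{enumerate}
\item[(i)] For every $r\le\infty$, a $C^r$-generic diffeomorphism with a dominated splitting has no acim at all. This covers partially hyperbolic diffeomorphisms and, by~\cite{BDP}, $C^1$-robustly transitive ones.
\item[(ii)] For a typical symplectomorphism, at almost every point either all the exponents vanish or none does.
\item[(iii)] Every partially hyperbolic $C^\infty$ symplectomorphism is a $C^\infty$ limit of symplectomorphisms whose exponents are simple and nonzero almost everywhere.
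\end{enumerate}

Avila and Bochi~\cite{AB} proved that $C^1$-generic maps have no acim, and suggested that for diffeomorphisms this may persist in finer topologies. For Anosov maps it does, by Liv\v sic and Sinai~\cite{LivsicSinai}. Their obstruction lives on periodic orbits, which are not available when some exponents vanish. Theorem~\ref{t.acim} settles the question in every $C^r$ topology, except for acims whose exponents are all zero. We do not treat those. They include the acims given by KAM theory near translations of tori, which are not rare in the sense of measure.

Shub and Wilkinson~\cite[Question~1a]{SW} proposed that, for generic $C^r$ conservative maps, one nonzero exponent should force all the others to be nonzero. For $C^1$ volume-preserving maps this was proved by Avila, Crovisier and Wilkinson~\cite{ACW}, in a form conjectured in~\cite{AB2}. For $C^1$-generic symplectic maps it is false~\cite{BV}. Statement (ii) is the $C^\infty$ symplectic version, with ``typical'' in place of ``generic''. In the volume-preserving case theorem~\ref{t.simple} leaves room for a single zero exponent. The alternative that all exponents vanish cannot be removed, again by KAM theory.

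Marin~\cite{Marin} obtained nonzero exponents in (iii) for two-dimensional center, under hypotheses that include accessibility, pinching and bunching. Marin, Obata and Poletti~\cite{MOP} obtained simple spectrum for certain classes of partially hyperbolic maps. On the set where no exponent vanishes, part (b) holds for every $g$ and is due to Pesin~\cite{Pesin}.

Both theorems come from theorem~\ref{t.atoms} below, a measurable substitute for accessibility that needs no uniform hyperbolicity of any kind. We use the invariance principle of Ledrappier and Avila--Viana~\cite{Led,AV}, with holonomies over Pesin blocks as in~\cite{Viana}. Independent perturbations at all small scales were used by Tsujii~\cite{Tsujii} to obtain non-integrability for Anosov flows. Here the invariant laminations have no continuation when the map varies. We get around this by resampling the perturbation in a small ball and applying a random matrix inequality.

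\section{Proof}

The tools are collected in \S\S\ref{ss.largest}--\ref{ss.cluster}. They are combined in \S\ref{ss.atoms} to prove theorem~\ref{t.atoms}, from which theorems~\ref{t.acim} and~\ref{t.simple} are deduced in \S\ref{ss.end}.

We embed $M$ in a Euclidean space. Distances, balls and orthogonal projections refer to this embedding.

\subsection{The largest acim}\label{ss.largest}

Let $g\in\Diff^1(M)$ have Jacobian $J$ with respect to $m$. The operator $v\mapsto (v\circ g)J^{1/2}$ is unitary on $L^2(m)$. Let $v_g\ge0$ be the projection of the constant $1$ on its fixed vectors, and put $\rho_g=v_g^2$. The measure $\rho_g m$ is invariant and has mass at most one.

Every acim is absolutely continuous with respect to $\rho_g m$. Indeed, if $\rho$ is an invariant density, then $1_{\{v_g=0\}}\sqrt\rho$ is a fixed vector orthogonal to $v_g$, hence to $1$, and so it vanishes. By the mean ergodic theorem, $g\mapsto\rho_g\in L^1(m)$ is a pointwise limit of continuous maps.

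On $\{\rho_g>0\}$ the Jacobian of $g^k$ equals $\rho_g/\rho_g\circ g^k$. By recurrence, the exponents add up to zero almost everywhere on this set. Let $Z(g)$ be the set of Lyapunov regular points along whose orbit $\rho_g>0$ and which have both positive and negative exponents. Then $g$ has a chaotic acim if and only if $m(Z(g))>0$. If $g$ preserves $m$, this is the set of theorem~\ref{t.simple}, up to a null set.

\begin{lemma}\label{l.baire}
If the maps without a chaotic acim are dense in $\Diff^r(M)$, then they contain a residual set.
\end{lemma}

\begin{proof}
These maps are the zeros of the nonnegative function
$$
\lambda(g)=\inf_k\frac1k\int\log\|Dg^k\|\,\rho_g\,dm .
$$
Let $\eps>0$. By Baire's theorem the continuity points of $g\mapsto\rho_g$ are dense. So any nonempty open set contains a nonempty open set $O$ on which $\log\|Dg^{\pm1}\|\le L$ for some $L\ge1$, and on which $\rho_g$ varies by less than $\eps/L$ in $L^1$. Take $g\in O$ with $\lambda(g)=0$, and $k$ for which the expression under the infimum is less than $\eps$. Then $\lambda<3\eps$ near $g$. Thus $\{\lambda<3\eps\}$ has dense interior.
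\end{proof}

\subsection{The random perturbation}\label{ss.random}

We use the scales
$$
R_j=2^{-j},\qquad \ell_j=R_j^2,\qquad \sigma_j=e^{-j^2},\qquad \delta_j=e^{-j^3},\qquad n_j=j^4 .
$$
Fix a finite atlas, made of volume-preserving or Darboux charts in the conservative cases. Let $\mathfrak a$ be the Lie algebra of all affine vector fields on $\R^d$, of the divergence-free ones, or of the Hamiltonian ones, according to the case.

For each $j\ge j_*$ choose a maximal $\ell_j/2$-separated subset of $M$. Its points are the \emph{sites} of level $j$. Color them with a number of colors independent of $j$, so that sites of the same color are more than $8\ell_j$ apart. Take a partition of unity $(\psi_Q)$ indexed by the sites of level $j$, where $\psi_Q$ is supported in $B(Q,\ell_j)$ and is $C/\ell_j$-Lipschitz.

Given a site $Q$ and $a\in\mathfrak a$, regard $a$ as a vector field in a chart centered at $Q$. Cutting off $a$, a primitive of $\iota_a m$, or a Hamiltonian, we get a vector field $X_{Q,a}$ that depends linearly on $a$ and generates a flow in $\cG$. It equals $a$ on $B(Q,2\ell_j)$, vanishes off $B(Q,3\ell_j)$, and satisfies $\|X_{Q,a}\|_{C^k}\le C_k\ell_j^{-k}|a|$.

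Let $\omega=(\omega_Q)$ be independent random elements of $\mathfrak a$, one for each site of each level, with a common smooth density supported in the unit ball. Let $h_Q$ be the time-one map of $X_{Q,\sigma_j\omega_Q}$. List the sites by level, and within a level by color, and put
$$
h_\omega=h_{Q_1}\circ h_{Q_2}\circ\cdots,\qquad g=g_\omega=f\circ h_\omega ,
$$
where $f\in\cG$ is arbitrary and fixed from now on. Maps of the same level and color have disjoint supports, and $\sum_j\sigma_j\ell_j^{-k}<\infty$ for every $k$. So the composition converges in $C^\infty$, uniformly in $\omega$. The law of $h_\omega$ has compact support, which shrinks to the identity as $j_*\to\infty$. We fix a large $j_*$. The maps $g_\omega^{\pm1}$ are then bounded in each $C^k$ norm.

\subsection{Flags and frames}\label{ss.frames}

We cover $Z(g)$ by countably many invariant sets $Z$, one for each \emph{type}. A type prescribes the numbers $u,s\ge1$ of positive and negative exponents, and a rational $\chi>0$ such that distinct members of $\{0\}\cup\{\text{exponents}\}$ differ by more than $2\chi$.

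In the conservative cases the type also selects an Oseledets space $E(x)$, by prescribing its dimension $c$ and the number of larger exponents. In the symplectic case we only select spaces with nonnegative exponent. In the dissipative case we put $E(x)=\bigwedge^dT_xM$ and $c=1$.

Let $G=\mathrm{Sp}(c,\R)$ if we are in the symplectic case and $E$ has exponent zero, and $G=\mathrm{GL}(c,\R)$ otherwise. We give $G$ a left-invariant Riemannian metric and a Haar measure, which is bi-invariant. A \emph{frame} at $x$ is an isomorphism $\R^c\to E(x)$, required to be symplectic when $G$ is. The frames form a bundle $\widehat Z\to Z$, with measure $m\times\text{Haar}$, and $Dg$ induces a map $\hat g$ of $\widehat Z$.

The space $E$ depends on both the past and the future, and we need to separate the two. In the conservative cases consider the flags
$$
p(x)=(E^{>}\subset E^{\ge}),\qquad q(x)=(E^{<}\subset E^{\le}),
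$$
where $E^>$ is the sum of the Oseledets spaces with exponent larger than that of $E$, and so on. Each of the quotients $V(p)=E^\ge/E^>$ and $V(q)=E^\le/E^<$ is naturally isomorphic to $E$. We represent a quotient by an orthogonal complement, and a flag by a pair of orthogonal projections. Thus flags are points of a Euclidean space.

The pairs $(x,p)$ and $(x,q)$ range over two compact smooth flag bundles. In the symplectic case we include in these bundles only the flags of the kind that can occur. For a positive exponent, $p$ consists of isotropic spaces and $q$ of coisotropic ones. For the zero exponent, the two spaces of each flag are symplectic orthogonals of each other. In the dissipative case there are no flags, conditions on them are void, and $V(p)=V(q)=\bigwedge^dT_xM$.

Let $L:T_xM\to T_yM$ be an isomorphism preserving the structure that defines $\cG$. Let $p$ be a flag at $x$ and $q$ a flag at $y$. We call $(L,p,q)$ \emph{transverse} if
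$$
LE^>\oplus E^\le=LE^\ge\oplus E^<=T_yM .
$$
In that case $E=E^\ge\cap L^{-1}E^\le$ is isomorphic to both $V(p)$ and $V(q)$, so $L$ induces a map $V(p)\to V(q)$. (In the dissipative case this map is $\bigwedge^dL$.) Choose smooth local frame fields $\tau$ of $V(p)$ and $\tau'$ of $V(q)$ on the flag bundles, and compact subsets $\cN$, $\cN'$ of their domains. Let $\Gamma(L,p,q)\in G$ be the matrix of the induced map in these frames.

\begin{lemma}\label{l.submersion}
For fixed $x,y,p,q$, the map $L\mapsto\Gamma(L,p,q)$ is a submersion.
\end{lemma}

\begin{proof}
This is clear in the dissipative case. Otherwise it suffices to extend the action on $E$ of the identity component of $G$ to a structure-preserving action on $T_xM$ that fixes $p$ and $L^{-1}q$. We have $T_xM=E^>\oplus E\oplus L^{-1}E^<$ and $c<d$. In the volume-preserving case, act on the other two summands by a compensating scalar. For a symplectic zero exponent, act on them trivially.

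For a symplectic positive exponent, the form puts $E$ in duality with the symplectic orthogonal $E'$ of $E^>\oplus L^{-1}E^<$. Use the dual action on $E'$ and the trivial action on the symplectic orthogonal of $E\oplus E'$.
\end{proof}

\subsection{Holonomies}\label{ss.holonomy}

We discuss unstable objects. The stable ones are obtained by replacing $g,p,\tau,\cN$ with $g^{-1},q,\tau',\cN'$. We write $y_k=g^{-k}y$. The Pesin unstable manifold of $x$ is $W^u(x)$, with distance $d_u$, volume $\vol$, and balls $W_r(x)$.

We recall the following facts about the absolutely continuous invariant measure $\rho_gm|_Z$; see \cite{Pesin}, \cite[Proposition~3.1]{LS} and \cite[Corollary~6.1.4]{LY}. There is a measurable partition $\zeta$ such that $\zeta(x)$ is a bounded neighborhood of $x$ in $W^u(x)$, for almost every $x$. The partitions $g^{-k}\zeta$ increase to the partition into points, and the atoms of $g^k\zeta$ exhaust the leaves. The conditional measures on the atoms are equivalent to $\vol$. The ratio of their densities at $y'$ and $y$ is $\prod_{k\ge1}J^u(y_k)/J^u(y'_k)$, where $J^u$ is the unstable Jacobian.

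If $y,y'$ lie on the same leaf and in a suitable subset of $Z$ of full measure, then
\begin{equation}\label{e.rho}
\frac{\rho_g(y')}{\rho_g(y)}=\prod_{k\ge1}\frac{J(y_k)}{J(y'_k)} .
\end{equation}
To see this, exhaust $Z$ mod $0$ by increasing compact sets on which $\log\rho_g$ is continuous. Almost every backward orbit visits one of them with frequency above $1/2$. So $\rho_g(y_k)/\rho_g(y'_k)\to1$ along a subsequence, which gives \eqref{e.rho}.

The conditional densities of $m|_Z$ therefore have ratio
$$
D(y,y')=\prod_{k\ge1}\frac{J^u(y_k)\,J(y'_k)}{J^u(y'_k)\,J(y_k)} .
$$
Fubini's theorem on the atoms of $g^k\zeta$, with $k\to\infty$, gives for $\phi\ge0$
\begin{multline}\label{e.transport}
\int_Z\int_{W^u(x)}\phi(x,y)\,d\vol(y)\,dm(x)\\
=\int_Z\int_{W^u(y)}\phi(x,y)\,D(y,x)\,d\vol(x)\,dm(y).
\end{multline}
Also, a subset of full measure in $Z$ has full volume in almost every leaf.

Say that $y\in Z$ has \emph{gap constant} $K\ge1$ if, for both spaces $S$ of $p(y)$,
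$$
|Dg^{-k}v|\ge K^{-1}e^{\chi k}\,\|Dg^{-k}|S\|\,\dist(v,S)\qquad(v\in T_yM,\ k\ge0).
$$
The next lemma is Brin's argument for H\"older continuity~\cite{Brin}, stopped at a finite time.

\begin{lemma}\label{l.brin}
There are $C$ and $\beta_0\in(0,1]$, depending only on $\chi$ and on the $C^2$ bounds, with the following property. Let $y,y'$ have gap constant $K$ for maps $g,g'$ of our family. Suppose that for some $g_0$ in the family and all $k\le n$, we have $g^{-k}=g_0^{-k}$ near $y$ and $g'^{-k}=g_0^{-k}$ near $y'$. Then
$$
|p_g(y)-p_{g'}(y')|\le CK\big(|y-y'|^{\beta_0}+e^{-\chi n}\big).
$$
\end{lemma}

\begin{proof}
Let $A,A'$ be the derivatives of $g_0^{-k}$ at $y,y'$, precomposed with the projections onto the tangent spaces. Let $S,S'$ be corresponding nonzero spaces of the two flags. For a uniform $L>1$ we have $\|A-A'\|\le L^k|y-y'|$ and $\|A|S\|\ge L^{-k}$ when $k\ge1$.

Take the largest $k\in[1,n]$ with $|y-y'|\le L^{-2k}$; if there is none, the conclusion is trivial. By symmetry assume $\|A'|S'\|\le\|A|S\|$. A unit vector $v\in S'$ then satisfies $|Av|\le2\|A|S\|$. Hence $\dist(v,S)\le2Ke^{-\chi k}+C|y-y'|$.
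\end{proof}

Put $\beta=\min(\beta_0,\chi\beta_0/2)$. For $y,y'\in Z$ on the same leaf, define $H^k_{y,y'}:V(p(y))\to V(p(y'))$ as follows: apply the map induced by $Dg^{-k}$, project orthogonally from $V(p(y_k))$ to $V(p(y'_k))$, and apply the map induced by $Dg^k$. The \emph{unstable holonomy} is $H_{y,y'}=\lim_k H^k_{y,y'}$. We regard it as a map $E(y)\to E(y')$ or, using $\tau$, as a matrix.

Let $\Lambda_K(g)$ be the set of $x\in Z$ whose \emph{plaque} $W=W_{1/K}(x)$ has the following properties, for all $y,y'\in W\cap Z$ and $k\ge1$.
\begin{enumerate}
\item[(P1)] The second fundamental form of $W$ is bounded by $K$, and $\vol(W\setminus Z)=0$.
\item[(P2)] $|y_k-y'_k|\le Ke^{-\chi k}d_u(y,y')$, and $\vol\{z\in W:|z_k-z|\le r\}\le Kr$ for all $r>0$.
\item[(P3)] The point $y$ has gap constant $K$, and $(y,p(y))\in\cN$.
\item[(P4)] If $z\in M$ and $|z_i-y_i|\le K^{-1}e^{-\chi i}$ for $0\le i\le k$, then $z$ is within $Ke^{-\chi k/2}$ of a point $z'\in W^u(y)$ with $d_u(y,z')\le K|y-z|$.
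\item[(P5)] $H_{y,y'}$ exists and lies in $G$. Moreover $\|H_{y,y'}-H^k_{y,y'}\|\le Ke^{-\beta k}$ and
$$
\dist(H_{y,y'},I)+|\log D(y,y')|\le Kd_u(y,y')^\beta .
$$
\end{enumerate}
These sets increase with $K$. A point of $Z$ at leaf distance less than $1/(2K)$ from $\Lambda_K(g)$ belongs to $\Lambda_{2K}(g)$. All the objects in the definition can be taken Borel in $(\omega,x)$. So the condition $x\in\Lambda_K(g_\omega)$ is coanalytic, hence measurable, in $(\omega,x)$.

\begin{lemma}\label{l.blocks}
Almost every $x\in Z$ with $(x,p(x))\in\operatorname{int}\cN$ belongs to some $\Lambda_K(g)$.
\end{lemma}

\begin{proof}
Take Lyapunov charts along the backward orbit of $x$, adapted to the Oseledets splitting, with a parameter $\eps\ll\chi\beta_0$; see \cite[\S5.6]{BP}, \cite[\S2]{LY}. Below, $K$ depends on $x$ and may grow from line to line, while $C$ does not depend on $\eps$.

The chart at $x_k$ has radius at least $K^{-1}e^{-\eps k}$. Its distortion, and the Lipschitz constant of the derivative of $g^{\pm1}$ in the charts, are at most $Ke^{\eps k}$. In the charts, $g^{\pm1}$ is $\eps$-close in the Lipschitz norm to a block diagonal linear map, whose blocks expand at the Lyapunov rates up to factors $e^{\pm\eps}$. The local unstable manifolds are smooth graphs of small slope, and $g^{-1}$ contracts them at a rate better than $e^{-\chi}$. This gives (P1) and the first part of (P2), for a small plaque $W$.

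We may assume that $x$ is not periodic, because $Dg^k=I$ at the density points of the fixed set of $g^k$. For $k$ larger than some $k_0$, the map $g^{-k}|W$ is $\frac12$-Lipschitz, so the set in (P2) has diameter at most $4r$. For $k\le k_0$, shrinking $W$ makes $|z_k-z|$ bounded below. This proves (P2).

In (P4) the points $z_i$ stay in the charts. Consider the distance from $z_i$ to the unstable graph, measured along the center-stable coordinates. One forward iterate multiplies it by at most $e^{C\eps}$. For $i=k$ it is at most $Ke^{-(\chi-\eps)k}$. Iterating up to $i=0$ gives (P4).

Along the backward orbit of $y\in W$, the derivatives in the charts are $\eps$-close to the block diagonal maps. So at each gap in the spectrum there is an invariant cone field, and a complementary invariant family of slower subspaces, which are graphs of small slope. When $y\in Z$ these subspaces form the Oseledets filtration of $y$. The growth rates on them, and on the quotients by them, obey the bounds given by the exponents of $x$, up to $C\eps$.

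It follows that $y_k$ has gap constant $Ke^{C\eps k}$. Together with lemma~\ref{l.brin}, this gives (P3). It also follows that the map induced by $Dg^{-k}$ on $V(p(y))$ has all its singular values within a factor $Ke^{C\eps k}$ of $e^{-\lambda k}$, where $\lambda$ is the exponent of $E(x)$.

The difference $H^{k+1}_{y,y'}-H^k_{y,y'}$ is a composition of three maps: the backward cocycle at $y$, a map whose norm is at most $C(|y_k-y'_k|+|p(y_k)-p(y'_k)|)$, and the forward cocycle ending at $y'$. By lemma~\ref{l.brin} with $g=g'=g_0$ and $n\to\infty$,
$$
\|H^{k+1}_{y,y'}-H^k_{y,y'}\|\le Ke^{C\eps k}\big(e^{-\chi k}d_u(y,y')\big)^{\beta_0}.
$$
Summing gives the estimates on $H$ in (P5). When $G$ is symplectic so is the limit, since the projection at time $k$ is symplectic up to an error of the same size. Finally, lemma~\ref{l.brin} applies equally to the unstable spaces, so the terms of the series $\log D$ satisfy the same bound.
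\end{proof}

The same estimate gives $H_{y',y''}H_{y,y'}=H_{y,y''}$, and holonomies commute with $\hat g$ by construction. By recurrence, every bounded piece of almost every leaf has a preimage inside a plaque. So holonomies are defined along almost every leaf.

A measurable function on $\widehat Z$ is \emph{$su$-invariant} if, off a null set, it takes equal values on frames related by an unstable or a stable holonomy.

\begin{thm}\label{t.atoms}
For almost every $\omega$ and every type, each $su$-invariant function $\widehat Z\to\R$ takes only countably many values off a null set.
\end{thm}

Such functions will be supplied by \eqref{e.rho} and by the next lemma.

\begin{lemma}\label{l.IP}
In the conservative cases there is a measurable family of probabilities $\mu_x$ on the projective spaces of $E(x)$, $x\in Z$, which is invariant off a null set under both holonomies.
\end{lemma}

\begin{proof}
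We use Ledrappier's theorem (\cite{Led}; see also \cite{AV}). Let $g$ be an automorphism of a probability space, and let $\mathcal B$ be a $\sigma$-algebra such that the $g^k\mathcal B$ increase to the full $\sigma$-algebra. Let $A$ be a $\mathcal B$-measurable matrix cocycle with $\log\|A^{\pm1}\|$ integrable and with a single Lyapunov exponent at almost every point. Then every $A$-invariant measurable family of probabilities on projective space is $\mathcal B$-measurable mod $0$.

Take any $Dg$-invariant family $\mu_x$; one exists by the Krylov--Bogolyubov argument. Let $\zeta$ be the stable version of the partition above, so that $g(\zeta(x))\subset\zeta(gx)$, and let $\mathcal B$ be its $\sigma$-algebra. Using the stable holonomies $H^s$, define a norm on $E(x)$ by
$$
\|v\|_x=\operatorname*{ess\,sup}_{y\in\zeta(x)}|H^s_{x,y}v| ,
$$
where $|\cdot|$ is the norm of $V(q(y))$. It is finite because atoms are bounded. It is invariant under holonomy within an atom, and $\|Dg\,v\|_{gx}\ge C^{-1}\|v\|_x$.

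Choose measurable bases that are orthonormal for the John ellipsoids of these norms and are related by holonomy within each atom. In these bases $Dg|E$ is a $\mathcal B$-measurable cocycle $A$, and $\|A^{-1}\|$ is bounded. The function $\log|\det A|$ is bounded below and measurably cohomologous to a bounded function. By the ergodic theorem and recurrence it is integrable, and hence so is $\log\|A\|$. A measurable change of basis between integrable cocycles does not alter the exponents.

So Ledrappier's theorem applies, and $\mu_x$ is invariant under holonomy within atoms of $\zeta$. By $Dg$-invariance, it is invariant along whole stable leaves. The same argument for $g^{-1}$ applies to the same family.
\end{proof}

\subsection{Resampling a cluster}\label{ss.cluster}

We fix the following \emph{data}:
\begin{itemize}
\item a type, frame fields $\tau,\tau'$ with compact sets $\cN,\cN'$, and an integer $K$;
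\item a smooth function $0\le\kappa(L,p,q)\le1$, compactly supported in the set of transverse triples whose flags lie in the interiors of $\cN$ and $\cN'$;
\item a smooth compactly supported $b:G\to[0,1]$, and a compact neighborhood $G_1$ of $\supp b$.
\end{itemize}
We will evaluate $\kappa$ and $\Gamma$ at points $p,q$ that are only close to flags. To do so, first retract $p$ and $q$ to the nearest flags at the source and the target of $L$, and multiply $\kappa$ by a cutoff supported where these retractions are smooth. Lemma~\ref{l.submersion} remains true on $\supp\kappa$.

From now on, constants $C,\gamma>0$ depend only on the data and on the family $(g_\omega)$. The level $j$ is large, and we drop it from $R,\ell,\sigma,n$.

Partition the sites of level $j$ into \emph{clusters}, according to their color and to the nearest point $z$ of a maximal $R$-separated set. There are at most $CR^{-d}$ clusters. Fix a cluster $\cC$ with center $z$, and \emph{freeze} all the variables $\omega_Q$ with $Q\notin\cC$, at all levels. The symbols $\E$ and $\P$ refer to the remaining variables. An object is \emph{frozen} if it does not depend on them. Let $g_0$ be the map obtained by setting them to zero.

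We can write $g=g^+\circ\prod_{Q\in\cC}h_Q\circ g^-$, where $g^\pm$ are frozen and uniformly smooth, and $g^-$ moves points by at most $C\sigma$. Therefore
\begin{equation}\label{e.local}
g=g^+\circ\exp(\sigma\omega_Q)\circ g^-\quad\text{on }B(Q,\ell),\ Q\in\cC,
\end{equation}
and $g=g_0$ off $B(z,2R)$. Take a constant $C_0\ge2$ such that $U'_0=B(g_0z,C_0R)$ contains the $R$-neighborhood of $g_0B(z,2R)$, and let $U_0=B(z,C_0R)$. Then $g=g_0$ off $U_0$, and $g^{-1}=g_0^{-1}$ off $U'_0$. Let $U,U'$ be the concentric balls of radius $(C_0+2)R$.

Define the set of points with a short return, and its complement near the cluster:
\begin{align*}
\Ret&=\{x\in\Lambda_{2K}(g):|x_k-x|\le R^{1/2}\text{ for some }1\le k\le n\},\\
Y_\omega&=(\Lambda_{2K}(g)\cap U)\setminus\Ret .
\end{align*}
Apply \eqref{e.transport} to the indicator of $\{x\in\Ret,\ d_u(x,y)<1/(8K)\}$. With (P1), (P2) and (P5), this gives
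\begin{equation}\label{e.ret}
m(\Ret)\le CnR^{1/2}.
\end{equation}

Let $\vartheta(r)=c_uR^{-u}(1-r/R)_+$, with $c_u$ chosen so that $\int_{\R^u}\vartheta(|v|)\,dv=1$. For $x\in Y_\omega$ and $A\in G_1$, define a measure on $M\times G$ by
$$
\nu^\omega_{x,A}(\phi)=\int_{W_{2R}(x)}\phi(y,H_{x,y}A)\,\vartheta(|x-y|)\,d\vol(y).
$$
Its mass is $1+O(R)$.

We have no control on how the set $Y_\omega$ varies with $\omega$. However, the geometry at its points hardly varies at all.

\begin{lemma}\label{l.frozen}
{\rm(a)} There is a frozen function $\bar p$ on $M$, with $\|\bar p\|_{C^\beta}\le C$, such that $|\bar p(x)-p_\omega(x)|\le e^{-\gamma n}$ for almost all $(\omega,x)$ with $x\in Y_\omega$.

{\rm(b)} If $\omega,\omega'$ differ only on $\cC$, and $x\in Y_\omega\cap Y_{\omega'}$, $A\in G_1$, then
$$
|\nu^\omega_{x,A}(\phi)-\nu^{\omega'}_{x,A}(\phi)|\le e^{-\gamma n}\|\phi\|_{C^\beta}.
$$
\end{lemma}

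\begin{proof}
Let $x\in Y_\omega$ and $y\in W_{5R}(x)$. By (P2), for $1\le k\le n$ the point $y_k$ is at distance at least $R^{1/2}-CR$ from $z$, so it is outside $\overline U$. Consequently:
\begin{equation}\label{e.same}
\text{for $k\le n$, all the maps $g_{\omega'}^{-k}$ coincide with $g_0^{-k}$ near $y$.}
\end{equation}

By lemma~\ref{l.brin}, for $x\in Y_\omega$ and $x'\in Y_{\omega'}$ we have
$$
|p_\omega(x)-p_{\omega'}(x')|\le C|x-x'|^\beta+Ce^{-\chi n}.
$$
Define each coordinate of $\bar p(x)$ as the essential infimum, over the pairs $(\omega',x')$ with $x'\in Y_{\omega'}$, of that coordinate of $p_{\omega'}(x')$ plus $C|x-x'|^\beta$. (If these pairs form a null set, put $\bar p=0$.) This proves (a), with $\bar p$ measurable in the frozen variables.

For (b), let $W,W'$ be the two plaques of $x$. By \eqref{e.same}, by (P2) for $g_{\omega'}$ and by (P4) for $g_\omega$, every point of $W'_{5R}(x)$ is within $Ce^{-\chi n/2}$ of $W_{CR}(x)$. Both plaques have bounded curvature, so their tangent spaces at $x$ make an angle $O(R)$. Near $x$ they are thus graphs over the ball of radius $2R$ in $T_xW$, with bounded second derivatives, at $C^0$ distance at most $Ce^{-\chi n/2}$. By interpolation their $C^1$ distance is at most $Ce^{-\chi n/4}$. In this common parametrization, the densities of the two measures $\vartheta\,d\vol$ differ by at most $R^{-C}e^{-\chi n/4}$.

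It remains to compare the holonomies at corresponding points $y\in W$, $y'\in W'$. Almost all of them lie in the respective sets $Z$. By \eqref{e.same} and lemma~\ref{l.brin}, the flags $p_\omega(y)$ and $p_{\omega'}(y')$ differ by at most $Ce^{-\beta n}$, and so do the two flags at $x$. For $k\le n$, both matrices $H^k$ are obtained from the endpoints and their flags by one formula, which involves only $g_0$ and $\tau$ and has Lipschitz constant at most $C^k$ on $\cN\times\cN$. By (P5) the two holonomies differ by at most $C^{k+1}e^{-\beta n}+Ce^{-\beta k}$. Take for $k$ a small fixed fraction of $n$.
\end{proof}

The stable counterparts of these objects, which live near $U'$, are denoted by $\Lambda'_K$, $\Ret'$, $Y'_\omega$ and $\bar q$.

In contrast with the plaques, the passage from $U$ to $U'$ is spread out by the randomness.

\begin{lemma}\label{l.density}
Let $Q\in\cC$, $x\in B(Q,\ell)$ and $A\in G_1$, and let $p,q$ be fixed. The measure
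$$
\phi\mapsto\E\Big[\kappa(Dg(x),p,q)\;\phi\big(gx,\Gamma(Dg(x),p,q)A\big)\Big]
$$
on $M\times G$ has a density with Lipschitz constant at most $\sigma^{-C}$.
\end{lemma}

\begin{proof}
A structure-preserving affine map is determined by its $1$-jet at a point, and every structure-preserving jet occurs. So by \eqref{e.local} the law of $(gx,Dg(x))$ has a smooth density, of $C^1$ norm at most $\sigma^{-C}$, on the manifold of structure-preserving jets $(y,L)$ with source $x$. By lemma~\ref{l.submersion}, the map $(y,L)\mapsto(y,\Gamma(L,p,q)A)$ is a submersion on $\supp\kappa$. By compactness this holds uniformly in $x,p,q,A$. Multiply the density by $\kappa$ and integrate along the fibers.
\end{proof}

The last tool is the matrix Khintchine inequality.

\begin{lemma}\label{l.matrix}
Let $S_1,\dots,S_k$ be independent random operators between two fixed Hilbert spaces of dimension at most $N$. If $\|\sum S_iS_i^*\|\le v$ and $\|\sum S_i^*S_i\|\le v$ almost surely, then
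$$
\E\Big\|\sum(S_i-\E S_i)\Big\|\le2\sqrt{2v\log(2N)} .
$$
\end{lemma}

\begin{proof}
By symmetrization the left side is at most $2\E\|\sum\pm S_i\|$, with independent random signs. Condition on the $S_i$ and apply \cite[Theorem~4.1.1]{Tropp}.
\end{proof}

\subsection{Proof of theorem~\ref{t.atoms}}\label{ss.atoms}

We will show that a function invariant along unstable plaques and a function invariant along stable plaques have almost no correlation at small scales. An $su$-invariant function is of both kinds, so it cannot oscillate rapidly.

\subsubsection{Step 1: the correlation at scale $\delta_j$.}

Write $\xi=(x,A)$ and $\eta=(y,A')$ for points of $M\times G$. Choose kernels $\Theta_j(\xi,\eta)\ge0$, supported where $\dist(\xi,\eta)\le\delta_j$, with Lipschitz norm at most $\delta_j^{-C}$. We take $\Theta_j$ to be the product of a kernel on $M$ and a kernel on $G$, each having integral one in either variable. On $G$ one can use a convolution kernel. On $M$ one can use $\sum_i\phi_i(x)\phi_i(y)/\int\phi_i\,dm$, for a fine partition of unity $(\phi_i)$. Put
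$$
\cK_j(\xi,\eta;p,q)=b(A)\,b(A')\,\kappa\;\Theta_j\big((gx,\Gamma A),\eta\big),
$$
where $\kappa$ and $\Gamma$ are evaluated at $(Dg(x),p,q)$. This function has Lipschitz norm at most $e^{Cj^3}$ in all its variables. If $p$ is any function of $x$ and $q$ is any function of $y$, then integrating first in the group variable gives
\begin{equation}\label{e.schur}
\int\cK_j\,d\xi\le C,\qquad\int\cK_j\,d\eta\le C .
\end{equation}

Given $\omega$, take a compact set $\Lambda\subset\Lambda_K(g)$. Let $w(x)=(1-4K\,d_u(x,\Lambda))_+$ on $Z$, and $w=0$ off $Z$. This weight is Lipschitz along unstable leaves and vanishes off $\Lambda_{2K}(g)$. Define $w'$ in the same way from a compact subset of $\Lambda'_K(g)$. For an $su$-invariant complex function $\Phi$ with $|\Phi|\le1$, put
\begin{align*}
F(x,A)&=w(x)\,\Phi\big(\tau(x,p(x))A\big),\\
F'(y,A')&=w'(y)\,(\Phi\circ\hat g^{-1})\big(\tau'(y,q(y))A'\big),\\
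B_j(\Phi)&=\iint F(\xi)\,\overline{F'(\eta)}\;\cK_j\big(\xi,\eta;p(x),q(y)\big)\,d\xi\,d\eta .
\end{align*}
Note that $\Phi\circ\hat g^{-1}$ is $su$-invariant too. As $j\to\infty$, the numbers $B_j(\Phi)$ converge to
\begin{equation}\label{e.limit}
B_\infty(\Phi)=\int\big|\Phi\big(\tau(x,p(x))A\big)\big|^2\,w(x)\,w'(gx)\,b(A)\,b(\Gamma A)\,\kappa\;d\xi ,
\end{equation}
where now $\kappa$ and $\Gamma$ are evaluated at $(Dg(x),p(x),q(gx))$. Indeed, by lemma~\ref{l.brin} the functions $p|\Lambda_{2K}$ and $q|\Lambda'_{2K}$ extend continuously to $M$. With these extensions, the forms defined by $\cK_j$ converge on continuous functions, and by \eqref{e.schur} they are uniformly bounded on $L^2$. So they converge on $L^2$. The limit pairs $F(x,A)$ with $F'(gx,\Gamma A)$, and these involve the same value of $\Phi$.

Steps 2--4 construct random variables $e_j$, independent of the choice of $\Phi,w,w'$, such that almost surely
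\begin{equation}\label{e.goal}
|B_j(\Phi)-B_{j-1}(\Phi)|\le e_j\ \text{ for all large $j$},\qquad\sum_je_j<\infty .
\end{equation}
Inserting $1=\sum_Q\psi_Q(x)$, we write $B_j(\Phi)-B_{j-1}(\Phi)=\sum_\cC I_\cC$, a sum over the clusters of level $j$. In Steps 2 and 3 we fix $\cC$ and freeze the other variables, as in \S\ref{ss.cluster}.

\subsubsection{Step 2: averaging along plaques.}

Define a positive operator $P_\omega$ on functions on $M\times G$ by
$$
\int(P_\omega\phi_1)\,\phi_2\,d\xi=\int_{Y_\omega\times G_1}\phi_1(x,A)\,\nu^\omega_{x,A}(\phi_2)\,d\xi .
$$
By \eqref{e.transport} and the invariance of Haar measure, $P_\omega\phi$ vanishes off $Z\times G$, and for $y\in Z$
\begin{equation}\label{e.P}
P_\omega\phi(y,A)=\int_{W_{2R}(y)}(1_{Y_\omega\times G_1}\phi)(x,H_{y,x}A)\,\vartheta(|x-y|)\,D(y,x)\,d\vol(x).
\end{equation}
Thus $P_\omega$ has norm at most $2$ on $L^1$ and on $L^\infty$.

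Let $O$ be the product of a ball of radius $C\ell$ with $G$. Since $u\ge1$, we have $\nu^\omega_{x,A}(O)\le C\ell/R=CR$. So $1_OP_\omega$ has norm at most $CR$ on $L^1$. All these bounds pass to the frozen operator $\bar P=\E P_\omega$. By interpolation,
\begin{equation}\label{e.spread}
\|\bar P\|_{L^2\to L^2}\le2,\qquad\|1_O\bar P\|^2_{L^2\to L^2}\le CR .
\end{equation}

We now show that $F$ is close to the range of $\bar P$. Put $\phi=F$ in \eqref{e.P}, with $(y,A)\in U_0\times\supp b$. By invariance, $\Phi$ comes out of the integral, for almost every $(y,A)$. What remains is the integral of $1_{Y_\omega}w\,\vartheta D$. Without the factor $1_{Y_\omega}$ it would equal $w(y)+O(R^\beta)$, by (P1) and (P5). That factor only removes the points of $\Ret\cap U$. Using \eqref{e.transport} again, we get
$$
\|F-P_\omega F\|_{L^1(U_0\times\supp b)}\le CR^{d+\beta}+Cm(\Ret\cap U).
$$

Let $\pi(x)=\P(x\in Y_\omega)$, a frozen function, and let $t=R^{1/8}$. Put
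$$
F_1=P_\omega(1_{\{\pi\ge t\}}F),\qquad
F^\sharp=1_{(Y_\omega\cap\{\pi\ge t\})\times G_1}\,\frac F\pi,\qquad
F_2=\bar PF^\sharp .
$$
Then $|F_1|\le2$, $|F_2|\le2/t$ and $\|F^\sharp\|_{L^2}\le Ct^{-1}R^{d/2}$. Moreover
\begin{equation}\label{e.F1}
\|F-F_1\|_{L^1(U_0\times\supp b)}\le Ca_\cC ,
\end{equation}
where
$$
a_\cC=R^{d+\beta}+m(\Ret\cap U)+m(Y_\omega\cap\{\pi<t\}).
$$
By Fubini's theorem,
\begin{equation}\label{e.rare}
\E\,m(Y_\omega\cap\{\pi<t\})\le t\,m(U)\le CtR^d .
\end{equation}

The integrals $\int F_1\phi$ and $\int F_2\phi$ are both integrals over $(Y_\omega\cap\{\pi\ge t\})\times G_1$. In the first, $F(x,A)$ is multiplied by $\nu^\omega_{x,A}(\phi)$. In the second it is multiplied by the conditional mean of $\nu^{\omega'}_{x,A}(\phi)$, given that $x\in Y_{\omega'}$. So lemma~\ref{l.frozen}(b) yields
\begin{equation}\label{e.F2}
\Big|\int(F_1-F_2)\,\phi\,d\xi\Big|\le Ce^{-\gamma n}\|\phi\|_{C^\beta}.
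\end{equation}
On the stable side we obtain in the same way $\bar P'$, $F'_1$, $F'_2=\bar P'F'^\sharp$ and $a'_\cC$.

\subsubsection{Step 3: cancellation within a cluster.}

For $Q\in\cC$, let $T_Q$ be the integral operator with kernel
$$
\psi_Q(x)\,(\cK_j-\cK_{j-1})\big(\xi,\eta;\bar p(x),\bar q(y)\big).
$$
By \eqref{e.local} it depends only on $\omega_Q$, so the $T_Q$ are independent. Let $T=\sum_{Q\in\cC}T_Q$ and $T^\circ=T-\E T$. The kernels of $T_Q$, $T$ and $T^\circ$ are supported in $(U_0\times\supp b)\times(U'_0\times\supp b)$ and have $C^\beta$ norm at most $e^{Cj^3}$. Their absolute values satisfy \eqref{e.schur}.

We make four replacements in $I_\cC$.
\begin{itemize}
\item Replace $p,q$ by $\bar p,\bar q$, which turns $I_\cC$ into $\langle F,TF'\rangle$. By \eqref{e.schur}, the pairs with $x\in\Ret$ or $y\in\Ret'$ contribute an error of at most $C(a_\cC+a'_\cC)$. By lemma~\ref{l.frozen}(a), the other pairs contribute at most $e^{Cj^3-\gamma n}$.
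\item Replace $T$ by $T^\circ$. For fixed $\xi,\eta$, the expectations of $\cK_j$ and $\cK_{j-1}$ equal $b(A)b(A')$ times two averages of the density of lemma~\ref{l.density}, both taken within distance $\delta_{j-1}$ of $\eta$. So the kernel of $\E T$, and hence the error, is at most $C\delta_{j-1}\sigma^{-C}$.
\item Replace $F,F'$ by $F_1,F'_1$. By \eqref{e.schur} and \eqref{e.F1}, the error is at most $C(a_\cC+a'_\cC)$.
\item Replace $F_1,F'_1$ by $F_2,F'_2$. By \eqref{e.F2} and the H\"older bound on the kernel, the error is at most $t^{-1}e^{Cj^3-\gamma n}$.
\end{itemize}
By our choice of scales, $t^{-1}e^{Cj^3-\gamma n}$ and $\delta_{j-1}\sigma^{-C}$ are smaller than $R^{d+\beta}$ for large $j$. Therefore
\begin{equation}\label{e.cluster}
|I_\cC|\le C\Big(a_\cC+a'_\cC+t^{-2}R^d\,\|\bar P^*T^\circ\bar P'\|_{L^2\to L^2}\Big).
\end{equation}
The right side does not involve $\Phi$, $w$ or $w'$.

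To estimate the norm, partition $M\times G_1$ into at most $e^{Cn}$ fixed sets of diameter at most $e^{-n}$. Let $\Pi$ be the orthogonal projection onto the span of their indicators. Then $\|T_Q-\Pi T_Q\Pi\|\le e^{Cj^3-\beta n}$, which remains negligible after summing over $Q$. The operators
$$
S_Q=\bar P^*\,\Pi T_Q\Pi\,\bar P'
$$
are independent, and act between frozen spaces of dimension at most $e^{Cn}$.

Let $O_Q=B(Q,C\ell)\times G$ and $O'_Q=B(g_0Q,C\ell)\times G$. The operator $\Pi T_Q\Pi$ has bounded norm, and its kernel is supported in $O_Q\times O'_Q$. By \eqref{e.spread} for $\bar P'$,
$$
S_QS_Q^*\le CR\;\bar P^*1_{O_Q}\bar P .
$$
The sets $O_Q$ have bounded overlap, so $\|\sum S_QS_Q^*\|\le CR$. Symmetrically, $\|\sum S_Q^*S_Q\|\le CR$. Lemma~\ref{l.matrix} now gives
\begin{equation}\label{e.norm}
\E\,\|\bar P^*T^\circ\bar P'\|\le C\sqrt{nR}.
\end{equation}

\subsubsection{Step 4: summation and conclusion.}

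Let $e_j$ be the sum of the right sides of \eqref{e.cluster} over the clusters of level $j$. There are at most $CR^{-d}$ of them, and the balls $U$, as well as the balls $U'$, have bounded overlap. By \eqref{e.ret}, \eqref{e.rare} and \eqref{e.norm}, the expectation of $e_j$ with respect to all the variables is at most
$$
C\big(R_j^\beta+j^4R_j^{1/2}+R_j^{1/8}+j^2R_j^{1/4}\big).
$$
This is summable in $j$, which proves \eqref{e.goal}.

Choose a countable collection of data that includes all types and all $K$, with functions $\kappa$ whose positivity sets cover the transverse triples, and with functions $b$ increasing to $1$. Fix $\omega$ such that \eqref{e.goal} holds for all these data.

Let $\Phi_0:\widehat Z\to\R$ be $su$-invariant. At most countably many of its level sets have positive measure. Let $N$ be the complement of their union; we must show that $N$ is null. The functions $\Phi_\theta=1_Ne^{i\theta\Phi_0}$, $\theta\in\R$, are $su$-invariant. By \eqref{e.limit} and \eqref{e.goal},
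$$
B_\infty(1_N)=B_\infty(\Phi_\theta)\le|B_j(\Phi_\theta)|+\sum_{k>j}e_k .
$$
For fixed $j$ and $\xi$, the integral over $\eta$ in $B_j(\Phi_\theta)$ is the Fourier transform at $\theta$ of a finite measure on $\R$ without atoms. By Wiener's theorem and dominated convergence, the mean of $|B_j(\Phi_\theta)|$ over $\theta\in[0,\theta_0]$ tends to zero as $\theta_0\to\infty$. Letting then $j\to\infty$, we get $B_\infty(1_N)=0$.

If $N$ had positive measure, lemma~\ref{l.blocks} and its stable version would give data and weights $w,w'$ for which the integrand of $B_\infty(1_N)$ is positive on a set of positive measure. So $N$ is null, and theorem~\ref{t.atoms} is proved. \qed

\subsection{Proof of theorems~\ref{t.acim} and~\ref{t.simple}}\label{ss.end}

Let $g=g_\omega$ satisfy the conclusion of theorem~\ref{t.atoms}. The law of $h_\omega$ does not depend on $f$, so whatever we prove about $g$ is typical.

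\subsubsection{Absence of chaotic acims.}

In the dissipative case a frame at $x$ is a nonzero $d$-vector $e$. Let $|e|_m$ be its volume, and put $\Phi(e)=\rho_g(x)\,|e|_m$. The holonomy $H_{y,y'}$ multiplies volume by $\prod_{k\ge1}J(y'_k)/J(y_k)$. So \eqref{e.rho} and its stable version say that $\Phi$ is $su$-invariant.

Each level set of $\Phi$ meets each fiber in at most two points, and is therefore null. By theorem~\ref{t.atoms}, $\widehat Z$ is null for every type. Hence $m(Z(g))=0$, and $g$ has no chaotic acim. Such maps are dense in $\Diff^\infty(M)$, hence in every $\Diff^r(M)$. Lemma~\ref{l.baire} completes the proof of theorem~\ref{t.acim}. \qed

\subsubsection{Simplicity of the spectrum.}

In a conservative case, suppose that $m(Z)>0$ for a type with $c\ge2$. Let $\mu_x$ be given by lemma~\ref{l.IP}. For a smooth real function $\phi$ on the projective space of $\R^c$ and a frame $e$ at $x$, put
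$$
\Phi_\phi(e)=\int\phi\;d(e^{-1}_*\mu_x).
$$
This function is $su$-invariant and smooth on each fiber. By theorem~\ref{t.atoms}, on almost every fiber it takes countably many values off a null set. Near a point where its derivative along the fiber is nonzero, all its level sets are null. So that derivative vanishes identically on almost every fiber.

Let $\phi$ run over a countable dense set. We obtain a probability $e^{-1}_*\mu_x$ on projective space that is invariant under the identity component of $G$. For $c\ge2$ there is none: the orthogonal matrices in that component act transitively, which forces the uniform measure, and the diagonal matrices do not preserve it.

Thus every Oseledets space that we can select has dimension one, almost everywhere on $Z(g)$. In the symplectic case, the negative exponents are simple by the symmetry of the spectrum. This proves part (a) of theorem~\ref{t.simple}.

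\subsubsection{The Kolmogorov property.}

By \cite[Theorem~B]{LY}, the Pinsker $\sigma$-algebra of $(g,m)$ coincides mod $0$ with the $\sigma$-algebra of measurable unions of unstable manifolds, and also with its stable analogue. It is generated mod $0$ by a single real function. The lift of this function to each $\widehat Z$ is $su$-invariant. By theorem~\ref{t.atoms}, the Pinsker $\sigma$-algebra is purely atomic on $Z(g)$.

The map $g$ permutes the atoms and preserves their volume, so each atom is invariant under some iterate. On that atom the iterate has trivial Pinsker $\sigma$-algebra, which means that it is a Kolmogorov automorphism. This proves part (b). \qed

\begin{thebibliography}{MOP}

\bibitem[AB1]{AB} A.~Avila, J.~Bochi. A generic $C^1$ map has no absolutely continuous invariant probability measure. \emph{Nonlinearity} 19 (2006), 2717--2725.

\bibitem[AB2]{AB2} A.~Avila, J.~Bochi. Nonuniform hyperbolicity, global dominated splittings and generic properties of volume-preserving diffeomorphisms. \emph{Trans. Amer. Math. Soc.} 364 (2012), 2883--2907.

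\bibitem[ACW]{ACW} A.~Avila, S.~Crovisier, A.~Wilkinson. Diffeomorphisms with positive metric entropy. \emph{Publ. Math. IH\'ES} 124 (2016), 319--347.

\bibitem[AV]{AV} A.~Avila, M.~Viana. Extremal Lyapunov exponents: an invariance principle and applications. \emph{Invent. Math.} 181 (2010).

\bibitem[BP]{BP} L.~Barreira, Ya.~Pesin. \emph{Nonuniform hyperbolicity}. Cambridge University Press, 2007.

\bibitem[BV]{BV} J.~Bochi, M.~Viana. The Lyapunov exponents of generic volume-preserving and symplectic maps. \emph{Ann. of Math.} 161 (2005), 1423--1485.

\bibitem[BDP]{BDP} C.~Bonatti, L.~J.~D\'iaz, E.~Pujals. A $C^1$-generic dichotomy for diffeomorphisms: weak forms of hyperbolicity or infinitely many sinks or sources. \emph{Ann. of Math.} 158 (2003), 355--418.

\bibitem[Br]{Brin} M.~Brin. H\"older continuity of invariant distributions. In \emph{Smooth ergodic theory and its applications}, Proc. Sympos. Pure Math. 69, AMS, 2001.

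\bibitem[HSY]{HSY} B.~Hunt, T.~Sauer, J.~Yorke. Prevalence: a translation-invariant ``almost every'' on infinite-dimensional spaces. \emph{Bull. Amer. Math. Soc.} 27 (1992), 217--238.

\bibitem[L]{Led} F.~Ledrappier. Positivity of the exponent for stationary sequences of matrices. In \emph{Lyapunov exponents}, Lecture Notes in Math. 1186, Springer, 1986, 56--73.

\bibitem[LSt]{LS} F.~Ledrappier, J.-M.~Strelcyn. A proof of the estimation from below in Pesin's entropy formula. \emph{Ergodic Theory Dynam. Systems} 2 (1982), 203--219.

\bibitem[LY]{LY} F.~Ledrappier, L.-S.~Young. The metric entropy of diffeomorphisms, I. \emph{Ann. of Math.} 122 (1985), 509--539.

\bibitem[LSi]{LivsicSinai} A.~N.~Liv\v sic, Ya.~G.~Sinai. Invariant measures that are compatible with smoothness for transitive C-systems. \emph{Dokl. Akad. Nauk SSSR} 207 (1972), 1039--1041.

\bibitem[M]{Marin} K.~Marin. $C^r$-density of (non-uniform) hyperbolicity in partially hyperbolic symplectic diffeomorphisms. \emph{Comment. Math. Helv.} 91 (2016); arXiv:1510.06300.

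\bibitem[MOP]{MOP} K.~Marin, D.~Obata, M.~Poletti. Simple Lyapunov spectrum of partially hyperbolic diffeomorphisms. arXiv:2507.12715.

\bibitem[P]{Pesin} Ya.~Pesin. Characteristic Lyapunov exponents and smooth ergodic theory. \emph{Russian Math. Surveys} 32 (1977), no.~4, 55--114.

\bibitem[SW]{SW} M.~Shub, A.~Wilkinson. Pathological foliations and removable zero exponents. \emph{Invent. Math.} 139 (2000), 495--508.

\bibitem[Tr]{Tropp} J.~Tropp. An introduction to matrix concentration inequalities. \emph{Found. Trends Mach. Learn.} 8 (2015), 1--230.

\bibitem[Ts]{Tsujii} M.~Tsujii. Exponential mixing for generic volume-preserving Anosov flows in dimension three. \emph{J. Math. Soc. Japan} 70 (2018), 757--821.

\bibitem[V]{Viana} M.~Viana. Almost all cocycles over any hyperbolic system have nonvanishing Lyapunov exponents. \emph{Ann. of Math.} 167 (2008), 643--680.

\end{thebibliography}

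\end{document}
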